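\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\bfC}{\mathbf{C}}
\newcommand{\bfF}{\mathbf{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frakn}{\mathfrak{n}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\pparen}[1]{(\!(#1)\!)}
\newcommand{\bbrac}[1]{[\![#1]\!]}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\lev}{lev}

\newtheorem{theorem}{Theorem}[section]
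\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{A Serre--Tate theorem for the field of norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11S15, 11S20, 11S31, 14L05, 11F80}
\keywords{field of norms, liftability, formal group, Lubin--Tate space, Sen operator}

\begin{document}

\begin{abstract}
Let $L/K$ be a totally ramified $p$-adic Lie extension of dimension $d\geq1$, with $K$ finite over $\Qp$. We attach to it a one-dimensional formal group of height $d$ with a Galois action. We prove that the action of $\Gal(L/K)$ on the field of norms lifts over a complete noetherian local ring if and only if this formal group deforms equivariantly over that ring. No Frobenius is assumed. The lifts that carry a commuting Frobenius correspond bijectively to the deformations to which the Frobenius isogeny lifts. We compute the Galois action on the formal group from the Sen operator. This answers Berger's lifting question for all such $L/K$. It also shows that, up to an unramified base change, liftability to characteristic $0$ without Frobenius implies liftability with Frobenius.
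\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime number and let $K$ be a finite extension of $\Qp$ with residue field $k=\bfF_q$. Fix a totally ramified Galois extension $L/K$ whose group $\Gamma$ is a $p$-adic Lie group of dimension $d\geq1$. The \emph{field of norms} $X_K(L)$ of Fontaine and Wintenberger \cite{Win83} is a local field $k\pparen{T}$ on which $\Gamma$ acts faithfully, and it has the same absolute Galois group as $L$.

For cyclotomic and Lubin--Tate extensions, the action of $\Gamma$ and the Frobenius lift together to a Cohen ring of $X_K(L)$. This is what allows one to describe Galois representations by $(\varphi,\Gamma)$-modules \cite{Fon90}. In this article we determine for which $L$, and over which coefficient rings, the action lifts, both with and without Frobenius.

\subsection{Liftability of the field of norms}

By a \textbf{coefficient ring} we mean a complete noetherian local ring $(R,\frakm)$ with residue field $k$. We put $A_R\coloneqq\varprojlim_i(R/\frakm^i)\pparen{T}$.

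\begin{definition}\label{def:lift}
An \textbf{$R$-lift} is a family $(F_g)_{g\in\Gamma}$ in $A_R$ such that $F_g$ reduces to $g(T)$ modulo $\frakm$ and $F_h\circ F_g=F_{gh}$ for all $g,h\in\Gamma$. A \textbf{Frobenius structure} on it is an element $P\in A_R$ that reduces to $T^q$ and commutes with every $F_g$. We denote by $\Lift(R)$ the set of $R$-lifts, and by $\Lift^\varphi(R)$ the set of $R$-lifts with a Frobenius structure, both up to conjugation by series that reduce to $T$.
\end{definition}

For a finite extension $F/\Qp$ with residue field $k$, the action is called \textbf{$F$-liftable} if $\Lift^\varphi(\calO_F)$ is nonempty. Berger asked when this happens \cite[Question 1.2]{Ber14}. Under the finite height hypothesis $P\in\calO_F\bbrac{T}$, he proved that $\Gamma$ is abelian, and Poyeton \cite{Poy22} related $L$ to the torsion points of a relative Lubin--Tate group.

Without that hypothesis, two particular towers were settled recently. For odd $p$, Wei \cite{Wei26} constructed an overconvergent lift for the anticyclotomic extension of $\mathbf{Q}_{p^2}$. In the other direction, Yuan \cite{Yua26} proved that for odd $p$ the false Tate curve extension $\Qp(\mu_{p^\infty},p^{1/p^\infty})$ is not $F$-liftable for any $F$. The obstruction found there appears modulo $p\varpi_F$, with $\varpi_F$ a uniformizer of $F$, and is extracted from the derivative of $P$. Yuan expects non-liftability to hold for the false Tate curve extension of every $K$ \cite[\S1.4]{Yua26}.

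\subsection{The formal group of a $p$-adic Lie extension}\label{subsec:fg}

Let $\calG_0$ be the Honda formal group law of height $d$ over $\bfF_p$, so that $[p](Z)=Z^{p^d}$. Its endomorphism ring over $\overline k$ is the maximal order $\calO_D$ of a central division algebra $D$ of dimension $d^2$ over $\Qp$. We write $f^\sigma$ for the result of applying $\sigma$ to the coefficients of a series $f$. In \S\ref{sec:group} we construct, from the action of $\Gamma$ on $k\pparen{T}$ alone, a continuous cocycle
\[
r\colon G_K\longrightarrow\calO_D^\times,\qquad r_{\sigma\sigma'}=r_{\sigma'}^\sigma\circ r_\sigma .
\]
It gives a representation of the Weil group
\[
\rho\colon W_K\longrightarrow D^\times,\qquad \rho(\sigma)\coloneqq r_\sigma^{-1}\circ\Pi^{\deg\sigma},
\]
where $\Pi(Z)=Z^q$ and $\sigma$ acts on $\overline k$ as the power $\Fr^{\deg\sigma}$ of the $q$-Frobenius. For the cyclotomic extension of $\Qp$, the cocycle $r$ is the cyclotomic character.

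\begin{definition}\label{def:def}
Put $R^{\nr}\coloneqq R\widehat\otimes_{W(k)}W(\overline k)$, with its $R$-linear actions of $G_K$ and $\Fr$. An \textbf{equivariant deformation} over $R$ is a formal group law $\calG$ over $R^{\nr}$ lifting $\calG_0$ such that every $r_\sigma$ lifts to an isomorphism $\widetilde r_\sigma\colon\calG\to\calG^\sigma$. Let $\Def(R)$ be the set of these, up to isomorphisms that reduce to the identity. Let $\Def^\varphi(R)\subset\Def(R)$ be the subset where $\Pi$ lifts to a homomorphism $\Phi\colon\calG\to\calG^{\Fr}$.
\end{definition}

Thus $\Def(R)$ is the set of $G_K$-fixed $R^{\nr}$-points of the Lubin--Tate space, a formal polydisc of dimension $d-1$.

\subsection{Main results}

Our main result reduces the lifting problem to this finite-dimensional one, in the way that the Serre--Tate theorem reduces deformations of an abelian variety to those of its $p$-divisible group.

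\begin{introthm}\label{thm:A}
There are maps $\Lift(R)\to\Def(R)$, natural in the coefficient ring $R$, with the following properties.
\begin{enumerate}
\item They admit a natural section. In particular, the action of $\Gamma$ on $X_K(L)$ lifts over $R$ if and only if $\Def(R)$ is nonempty.
\item They induce bijections $\Lift^\varphi(R)\xrightarrow{\sim}\Def^\varphi(R)$.
\end{enumerate}
\end{introthm}

The next theorem computes $\rho$. Let $\bfC$ be the completion of $\overline K$, let $\frakg$ be the Lie algebra of $\Gamma$ with the adjoint action of $G_K$, and let $\Theta\in\frakg\otimes\bfC$ be the Sen operator. Let $X$ be the Fargues--Fontaine curve, with its point $\infty$ of residue field $\bfC$. The bundle $\calO_X(1/d)$ has endomorphism algebra $D$. We denote it by $\calE_\rho$ when $\sigma\in G_K$ acts on it by $r_\sigma^{-1}\circ\sigma$. This equivariant bundle determines $\rho$ up to conjugacy in $D^\times$.

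\begin{introthm}\label{thm:B}
The equivariant bundle $\calE_\rho$ is isomorphic to the sheaf of those meromorphic sections of $\frakg\otimes\calO_X$ that are regular away from $\infty$ and have at most a simple pole at $\infty$, in the direction of $\Theta$. In particular, there is an equivariant exact sequence
\begin{equation}\label{eq:modif}
0\longrightarrow\frakg\otimes\calO_X\longrightarrow\calE_\rho\longrightarrow\infty_*\bfC(-1)\longrightarrow0 .
\end{equation}
\end{introthm}

In characteristic $0$ we obtain the following criterion. It shows that the Frobenius imposes almost no extra condition, and that non-liftability is always detected modulo a power of $p$ which does not depend on the coefficient ring.

\begin{introthm}\label{thm:C}
The following conditions are equivalent.
\begin{enumerate}
\item $\Lift(\calO_F)$ is nonempty for some finite extension $F/\Qp$ with residue field $k$.
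\item For every $n$, there is a coefficient ring $R$ with $p^nR\neq0$ such that $\Lift(R)$ is nonempty.
\item The image $\rho(I_K)$ of the inertia group is abelian.
\item For some finite unramified extension $K'/K$ and some $F$, the action of $\Gal(LK'/K')$ on its field of norms is $F$-liftable.
\end{enumerate}
Moreover, one can take $K'=K$ in \textup{(4)} if and only if $\rho(W_K)$ is abelian.
\end{introthm}

\begin{corollary}\label{cor:main}
\leavevmode
\begin{enumerate}
\item If $d=1$, then $\Lift^\varphi(R)$ has exactly one element for every $R$.
\item If $\Gamma$ is abelian, the conditions of Theorem \ref{thm:C} hold if and only if $\Theta$ is an eigenvector for a subfield of $\End_{\Qp}(\frakg)$ of degree $d$.
\item Suppose that $\frakg$ is not abelian, and that either $\frakg$ has nonzero center or $-1$ is not an eigenvalue of $\ad\Theta$. Then there is an $n$ such that $\Lift(R)$ is empty whenever $p^nR\neq0$.
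\item For every $L/K$ and every $n$, there is a finite extension $K'/K$, with residue field $k'$, such that $LK'/K'$ is totally ramified and has a $W_n(k')$-lift with a Frobenius structure.
\end{enumerate}
\end{corollary}

For the false Tate curve extension $K(\mu_{p^\infty},\varpi_K^{1/p^\infty})$, viewed over its maximal unramified subextension, $\frakg$ is an extension of $\Qp$ by $\Qp(1)$. The eigenvalues of $\ad\Theta$ are $0$ and $1$. So (3) confirms Yuan's expectation for all $K$ and $p$, and it does so without using the Frobenius. By (4), the precision at which the obstruction appears is unbounded under finite base change.

\subsection{Motivation and strategy of the proof}

The proof in \cite{Yua26} produces from $P$ a differential form that is invariant under part of $\Gamma$. We regard this form as the first-order term of a formal group. Lubin \cite{Lub94} suggested looking for a formal group behind an invertible series that commutes with a noninvertible one. Here the formal group is already forced by the invertible series.

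\begin{itemize}
\item \textbf{From lifts to formal groups (\S\S\ref{sec:interp}--\ref{sec:group}).} We use $\delta_\gamma\coloneqq\gamma(T)-T$ as a coordinate on $\Gamma$ near $1$. By Taylor's formula, $\delta_{g\gamma}$ is a power series in $\delta_g$. Commutators are very small, so it is nearly a power series in $\delta_\gamma$ as well. We prove a statement of Hartogs type: $\delta_{g\gamma}$ has an asymptotic expansion in the two variables jointly. The tool is Lagrange interpolation at a sparse set of nodes spread over many scales, as in Wiener's criterion in potential theory. The expansion is a formal group law. Its height is read off from the ramification numbers, as in \cite{LS07}.
\item \textbf{From formal groups to lifts (\S\ref{sec:canonical}).} The law makes $\calG_0$ act on the separable closure of $X_K(L)$. We find coordinates in which this action is a translation up to any given order. They are unique up to multiples of $p^n$ in $\calG_0$, and such multiples lift canonically. This last step is borrowed from Drinfeld's proof of the Serre--Tate theorem \cite[\S1]{Kat81}.
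\item \textbf{The Sen operator (\S\ref{sec:sen}).} Differentiating these coordinates along $\Gamma$ gives a map from $\frakg$ to $H^0(X,\calE_\rho)$. Berger and Colmez \cite{BC16} showed that $\Theta$ kills the locally analytic vectors of $\widehat L$. We prove an approximate version of this fact, which shows that our map kills $\Theta$ at $\infty$. The resulting modification is of the kind that classifies $p$-divisible groups over $\calO_{\bfC}$ in \cite{SW13}.
\end{itemize}
The main results are deduced in \S\ref{sec:proofs}.

\begin{remark}
We do not describe the fibers of $\Lift(R)\to\Def(R)$. Nor do we study when a lift is overconvergent or of finite height.
\end{remark}

\subsection{Notation}
\begin{itemize}
\item We put $E\coloneqq X_K(L)=k\pparen{T}$ and $Q\coloneqq p^d$. The separable closure $E^s$ is a $G_K$-stable subfield of the tilt $\bfC^\flat$, and $H\coloneqq G_L$ equals $\Gal(E^s/E)$ \cite[\S\S3--4]{Win83}. The valuation $v$ on $\bfC^\flat$ satisfies $v(T)=1$.
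\item We fix an open normal uniform subgroup $\Gamma_0\subset\Gamma$ and put $\Gamma_m\coloneqq\Gamma_0^{p^m}$. Then $[\Gamma_m:\Gamma_{m+1}]=Q$ and $[\Gamma_a,\Gamma_b]\subset\Gamma_{a+b}$ \cite{DDMS99}. An element $\gamma\in\Gamma_m\setminus\Gamma_{m+1}$ has \textbf{level} $\lev(\gamma)=m$.
\item The symbols $\oplus$, $\ominus$ and $[p^n]$ refer to the formal group law in which the points under discussion live.
\item In \S\S\ref{sec:interp}--\ref{sec:canonical}, the ring $R$ is artinian, $\frakm^\ell=0$ and $A\coloneqq R\pparen{T}$. A bar denotes reduction modulo $\frakm$.
\end{itemize}

\section{Finite-precision lifts and interpolation}\label{sec:interp}

\subsection{Substitution and \'etale extensions}

The ring $A$ is artinian local with residue field $E$. Let $A^s$ be its strict henselization, with residue field $E^s$. It contains $R^{\nr}$. It is a union of finite \'etale $A$-algebras $A'=R'\pparen{T'}$, with $R'$ finite unramified over $R$. Let $\frakn\subset A^s$ be the set of elements whose reduction has positive valuation. They are topologically nilpotent, so power series over any $R'$ can be evaluated on $\frakn$.

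\begin{lemma}\label{lem:pbasis}
Let $\psi$ be the composite of an element of $G_K$ and a power of the map $x\mapsto x^q$ on $E^s$. Let $x\in E^s$ not be a $p$-th power, and let $\widetilde x,y\in A^s$ lift $x$ and $\psi(x)$. Then $\psi$ lifts uniquely to an $R$-algebra endomorphism of $A^s$ sending $\widetilde x$ to $y$. This endomorphism is continuous on every $A'$.
\end{lemma}

\begin{proof}
The map $R[X]\to A^s$ sending $X$ to $\widetilde x$ is flat. Its reduction has zero cotangent complex, because $x$ is a $p$-basis of $E^s$. Hence the map is formally \'etale, which gives existence and uniqueness. Substituting the image of $T$ for $T$ defines a continuous lift of $\psi$ on $A$, and this lift extends continuously to each $A'$ by \'etaleness. It is the given endomorphism, by uniqueness for $x=T$.
\end{proof}

The Taylor map $f\mapsto f(T+Z)$ extends by \'etaleness to a homomorphism
\[
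\tau\colon A^s\longrightarrow A^s\bbrac{Z},\qquad \tau(f)=f(T+Z)=\sum_{j\geq0}f^{[j]}Z^j .
\]
For an endomorphism $\psi$ of $A^s$ as in Lemma \ref{lem:pbasis}, put $h_\psi(Z)\coloneqq\tau(\psi T)-\psi T$. The chain rule reads
\begin{equation}\label{eq:chain}
\tau(\psi f)=\tau(f)^\psi\circ h_\psi,\qquad h_{\psi\psi'}=h_{\psi'}^\psi\circ h_\psi .
\end{equation}

An $R$-lift is an action of $\Gamma$ on $A$ by substitutions $g(f)=f\circ F_g$. It extends uniquely to an action of $G_K$ on $A^s$ lifting the action on $E^s$. Likewise, a Frobenius structure gives an endomorphism $\varphi$ of $A^s$ that lifts $x\mapsto x^q$ and commutes with $G_K$. Until the end of \S\ref{sec:group}, we fix an $R$-lift and put $\delta_\gamma\coloneqq\gamma(T)-T$.

\subsection{Ramification estimates}

Let $e=v_K(p)$. By Sen's theorem \cite{Sen72}, an element of level $m$ has upper ramification break $em+O(1)$. Hence the Herbrand function $\int_0^u[\Gamma:\Gamma^t]\,dt$ has order of magnitude $Q^{u/e}$. Its value at the upper break of $\gamma$ is $v(\overline\delta_\gamma)-1$ \cite[\S3.3]{Win83}. So there are constants $0<c_1<c_2$ such that
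\begin{equation}\label{eq:sen}
c_1Q^{\lev(\gamma)}\leq v(\overline\delta_\gamma)\leq c_2Q^{\lev(\gamma)}\qquad(\gamma\in\Gamma_0\setminus\{1\}).
\end{equation}

We need the lower bound in $A$ as well. For an integer $\beta\geq1$, put
\[
w\Bigl(\sum a_nT^n\Bigr)\coloneqq\min_n\bigl(n+\beta\operatorname{ord}_{\frakm}(a_n)\bigr).
\]
This function is ultrametric, satisfies $w(fg)\geq w(f)+w(g)$, and differs from the $T$-adic order by a bounded amount. Definition \ref{def:lift} does not require $F_g$ to be continuous in $g$, but the next lemma shows that it is.

\begin{lemma}\label{lem:growth}
There are $\beta$ and $c>0$ such that $w(\delta_\gamma)\geq1+cQ^m$ for all large $m$ and all $\gamma\in\Gamma_m$. These $\gamma$ preserve $w$.
\end{lemma}

\begin{proof}
For $s\geq1$, let $\calA_s$ be the set of substitutions $\sigma$ with $w(\sigma T-T)\geq1+s$. Such a $\sigma$ satisfies $w(\sigma f-f)\geq w(f)+s$ for all $f$. As $R$ is finite, $\calA_1$ is a pro-$p$ group of isometries, and the $\calA_s$ are open normal subgroups. Let $\mathcal N$ be the group of all substitutions that reduce to the identity. It is killed by $p^\ell$, because $\sigma\equiv1\bmod\frakm^i$ implies $\sigma^p\equiv1\bmod\frakm^{i+1}$.

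Let $\gamma_1,\dots,\gamma_d$ be a basis of $\Gamma_0$, and choose $\beta$ so large that they act through $\calA_1$. Let $j_i\colon\Zp\to\calA_1$ be the continuous homomorphism with $j_i(1)=\gamma_i$. For $a\in\Zp$, the substitution $\gamma_i^a$ commutes with $\gamma_i$, and hence with $j_i(\Zp)$. So $a\mapsto j_i(a)^{-1}\gamma_i^a$ is a homomorphism from $\Zp$ to $\mathcal N$, and it is trivial on $p^\ell\Zp$. Every element of $\Gamma_\ell$ has the form $\prod\gamma_i^{a_i}$ with $a_i\in p^\ell\Zp$. Therefore $\Gamma_\ell$ acts through $\calA_1$.

Let $\gamma\in\Gamma_\ell\setminus\{1\}$ and $s=v(\overline\delta_\gamma)-1$. The reduction of $\gamma$ has a lift in $\calA_s$. So $\gamma\in\calA_s(\mathcal N\cap\calA_1)$, and $\gamma^{p^\ell}\in\calA_s$. The lemma now follows from \eqref{eq:sen}, since $\Gamma_{m+\ell}$ consists of the $p^\ell$-th powers of the elements of $\Gamma_m$.
\end{proof}

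\subsection{The interpolation formula}

Let $\calS$ be the ring of series $S=\sum S_jZ^j\in A\bbrac{Z}$ for which
\[
w(S)\coloneqq\inf_j\,(w(S_j)+j)>-\infty .
\]
They can be evaluated at $\delta_\gamma$ for $\gamma$ near $1$. For $f\in A$ we have $\tau(f)\in\calS$, $w(\tau f)\geq w(f)$ and $\tau(f)(\delta_\gamma)=\gamma(f)$.

The next proposition recovers the coefficients of $S$ from its values on the orbit. What matters is that the precision gained, of order $Q^m\log m$, is much larger than the denominators, of order $Q^m$. Put $m'\coloneqq m-\lfloor m/3\rfloor$.

\begin{proposition}\label{prop:interp}
There are constants $c'>0$ and $C_j$ $(j\geq0)$ with the following property. For every large $m$, there are a finite set $\Sigma_m\subset\Gamma_{m'}$ and elements $a_{m,j,g}\in A$ $(j\geq0,\ g\in\Sigma_m)$ such that $w(a_{m,j,g})\geq-C_jQ^m$ and
\[
w\Bigl(S_j-\sum_{g\in\Sigma_m}a_{m,j,g}\,S(\delta_g)\Bigr)\geq w(S)+(c'\log m-C_j)Q^m\qquad\text{for all }S\in\calS .
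\]
\end{proposition}

\begin{proof}
For $1\leq t\leq m/3$, define an integer $0\leq s_t<t$ by
\[
Q^{s_t}\leq Q^{t-1}/t<Q^{s_t+1}.
\]
Choose a nontrivial coset of $\Gamma_{m-t+1}$ in $\Gamma_{m-t}$. Let $\Sigma^{(t)}$ be a set of representatives of its $Q^{s_t}$ classes modulo $\Gamma_{m-t+1+s_t}$, and put $\Sigma_m\coloneqq\bigcup_t\Sigma^{(t)}$. For distinct $g,h\in\Sigma_m$, both $g$ and $g^{-1}h$ have level less than $m$. We have
\begin{equation}\label{eq:gain}
\sum_{g\in\Sigma_m}Q^{\lev(g)}\geq Q^{m-2}\sum_{t\leq m/3}\frac1t .
\end{equation}

We claim that there is a constant $C$, independent of $m$, such that
\begin{equation}\label{eq:loss}
\sum_{h\in\Sigma_m\setminus\{g\}}\bigl(v(\overline\delta_h-\overline\delta_g)-v(\overline\delta_h)\bigr)\leq CQ^m\qquad(g\in\Sigma_m).
\end{equation}
Let $g\in\Sigma^{(t)}$. The terms with $v(\overline\delta_h)\neq v(\overline\delta_g)$ are at most $0$. By \eqref{eq:sen}, the remaining $h$ lie in a bounded number of the sets $\Sigma^{(t')}$. It is therefore enough to bound the sum of $v(\overline\delta_h-\overline\delta_g)=v(\overline\delta_{g^{-1}h})$ over one set $\Sigma^{(t')}$. If $t'\neq t$, then $\lev(g^{-1}h)\leq m-t'$, and the sum is at most $c_2Q^{m-t'+s_{t'}}\leq c_2Q^m$. If $t'=t$, then $\lev(g^{-1}h)$ takes $s_t$ values, and the value $a$ occurs at most $Q^{m-t+1+s_t-a}$ times. The sum is then at most $c_2s_tQ^{m-t+1+s_t}\leq c_2Q^m$. This proves \eqref{eq:loss}.

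Now let $S\in\calS$ be nonzero. After multiplying by a power of $T$, we may assume $w(S)=0$. Put $Z=TY$, $\varepsilon_g=\delta_g/T$ and $A^\circ=\{f:w(f)\geq0\}$, so that $S\in A^\circ\bbrac{Y}$. Dividing successively by the $Y-\varepsilon_g$, whose differences are units of $A$, we get
\[
S=S^*\prod_{g}(Y-\varepsilon_g)+\sum_gS(\delta_g)L_g(Y),\qquad L_g(Y)\coloneqq\prod_{h\neq g}\frac{\delta_h}{\delta_h-\delta_g}\Bigl(1-\frac Y{\varepsilon_h}\Bigr),
\]
with $S^*\in A^\circ\bbrac{Y}$. Let $T^ja_{m,j,g}$ be the coefficient of $Y^j$ in $L_g$. By Lemma \ref{lem:growth}, the coefficient of $Y^j$ in the first term has $w\geq c\sum_gQ^{\lev(g)}-jcQ^m$. Together with \eqref{eq:gain}, this gives the error estimate.

It remains to bound $a_{m,j,g}$. Each factor $x=\delta_h$ or $x=\delta_h-\delta_g$ has $w(x)\geq0$ and $v(\overline x)\leq c_2Q^m$. So we can write
\[
x=T^{v(\overline x)}x_0(1+y),\qquad x_0\in R\bbrac{T}^\times,\quad y\in\frakm A,\quad w(y)\geq-c_2Q^m .
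\]
Since $\frakm^\ell=0$, a product of any number of factors $(1+y)^{\pm1}$ has $w\geq-\ell c_2Q^m$. By \eqref{eq:loss}, we get $w(L_g(0))\geq-(C+\ell c_2)Q^m$. In the same way, $w(1/\varepsilon_h)\geq-(\ell+1)c_2Q^m$. The bound on $a_{m,j,g}$ follows.
\end{proof}

\section{From lifts to formal groups}\label{sec:group}

In this section, we show that the multiplication of $\Gamma$ is asymptotic to a formal group law, and we define the cocycle $r$ and the map of Theorem \ref{thm:A}.

\subsection{Asymptotic expansions}

On a finite \'etale algebra $A'=R'\pparen{T'}\subset A^s$, we write $w$ for the $T'$-adic order, rescaled so that the reduction of $T$ has order $1$. On $A$ this agrees with the previous $w$ up to a bounded error, which is harmless below. We write $S_{<N}$ for the truncation of a series $S$ in total degree less than $N$.

\begin{definition}
Let $\Psi$ be a function on a neighborhood of $1$ in $\Gamma^a$ with values in some $A'$, and let $S\in A^s\bbrac{X_1,\dots,X_a}$. We write $\Psi\sim S$ if, for every $b>0$ and every sufficiently large $N$, we have
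\[
w\bigl(\Psi(\gamma_1,\dots,\gamma_a)-S_{<N}(\delta_{\gamma_1},\dots,\delta_{\gamma_a})\bigr)\geq bQ^m\qquad(\gamma_1,\dots,\gamma_a\in\Gamma_m)
\]
as soon as $m$ is large in terms of $b$ and $N$.
\end{definition}

By Lemma \ref{lem:growth}, a fixed polynomial with no terms of degree less than $N$ takes values with $w\geq NcQ^m-O(1)$ on $\Gamma_m^a$. It follows that expansions can be added and multiplied, and that those without constant term can be substituted into power series over $R'$. It also follows that they can be composed: if $\Psi\sim S$, and if maps $\mu_i$ send $\Gamma_m^{a'}$ into $\Gamma_m$ for large $m$ and satisfy $\delta_{\mu_i}\sim S_i$, then $\Psi(\mu_1,\dots,\mu_a)\sim S(S_1,\dots,S_a)$.

\begin{lemma}\label{lem:unique}
A function has at most one expansion.
\end{lemma}

\begin{proof}
Suppose that $0\sim S\neq0$. Let $i$ be maximal such that $S$ has coefficients in $\frakm^iA^s$. Applying a suitable linear form on $\frakm^i/\frakm^{i+1}$, we reduce to the case $R=k$. Let $X^\nu$ be the monomial of $S$ for which $(\nu_a,\dots,\nu_1)$ is lexicographically least. Choose integers $l_1,\dots,l_a\geq0$ with $c_1Q^{l_i}>c_2\sum_{j<i}\nu_jQ^{l_j}$, and take $\gamma_i$ of level $m+l_i$. By \eqref{eq:sen}, for each $N>|\nu|$ and all large $m$, this monomial strictly dominates in $S_{<N}(\delta_{\gamma_1},\dots,\delta_{\gamma_a})$. The valuation of that value is thus at most $b_0Q^m$, with $b_0$ independent of $N$. This contradicts $0\sim S$.
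\end{proof}

Let $K'/K$ be a finite Galois extension, and let $A'=R'\pparen{T'}$ correspond to the field of norms of $LK'$. The open subgroup $\Gal(LK'/K')$ of $\Gamma$ acts on $A'$, compatibly with enlarging $K'$. So for $f\in A^s$, the element $\gamma(f)$ is defined when $\gamma\in\Gamma$ is near $1$.

\begin{lemma}\label{lem:taylor}
There is a constant $C$ such that, for $f\in A'$ and $\gamma$ near $1$,
\[
\gamma(f)=\sum_jf^{[j]}\delta_\gamma^j\qquad\text{and}\qquad w(f^{[j]})\geq w(f)-C(j+1).
\]
In particular, $\gamma(f)\sim\tau(f)$.
\end{lemma}

\begin{proof}
We may assume that $LK'/K'$ is totally ramified. Lemma \ref{lem:growth} for this extension shows that $\delta'_\gamma=\gamma(T')-T'$ tends to $0$. So the statement holds in the coordinate $T'$. Taking $f=T$ there expresses $\delta_\gamma$ as a series in $\delta'_\gamma$. Its linear coefficient is a unit, and the poles of its coefficients grow at most linearly. The inverse series has the same properties, and we substitute it.
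\end{proof}

\subsection{The group law}

\begin{proposition}\label{prop:law}
There is a commutative formal group law $M$ over $A$ such that the function $(\gamma,g)\mapsto\delta_{g\gamma}$ has expansion $M(X,Y)$. It has the following properties.
\begin{enumerate}
\item As a function of $\gamma$, and coefficientwise in $Z$, we have $h_\gamma(Z)\sim M(X,Z)-X$.
\item If $\psi\in G_K$, or if $\psi=\varphi$ is a Frobenius structure, then $h_\psi$ is a homomorphism from $M$ to $M^\psi$.
\item The reduction $\overline M$ does not depend on the lift, and it has height $d$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $j\geq0$. We first expand the function $\gamma\mapsto(\gamma T)^{[j]}$. For large $m$, put
\[
B_{j,m}\coloneqq\sum_{g\in\Sigma_m}a_{m,j,g}\,\tau(gT)\in\calS,\qquad\text{so that}\quad w(B_{j,m})\geq-C_jQ^m .
\]
Let $\gamma,g\in\Gamma_{m'}$. The values $\tau(\gamma T)(\delta_g)=g\gamma(T)$ and $\tau(gT)(\delta_\gamma)=\gamma g(T)$ differ by an element with $w\geq cQ^{4m/3}$, because the commutator of $g$ and $\gamma$ lies in $\Gamma_{2m'}$. Proposition \ref{prop:interp}, applied to $\tau(\gamma T)$, therefore gives
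\begin{equation}\label{eq:approx}
w\bigl((\gamma T)^{[j]}-B_{j,m}(\delta_\gamma)\bigr)\geq(c'\log m-C_j)Q^m\qquad(\gamma\in\Gamma_{m'})
\end{equation}
for large $m$.

The series $B_{j,m+1}-B_{j,m}$ has $w\geq-C_jQ^{m+1}$. By \eqref{eq:approx}, its values at the nodes $\delta_g$ with $g\in\Sigma_{m+1}$ have $w\geq(c'\log m-C_j)Q^m$. We apply Proposition \ref{prop:interp} a second time, with $m+1$ in place of $m$. It shows that the $i$-th coefficient of this series has $w\geq(c'\log m-C_{ij})Q^m$, for some constant $C_{ij}$. Hence the $i$-th coefficient of $B_{j,m}$ converges to some $M_{ij}\in A$, with an error satisfying the same bound.

For $\gamma\in\Gamma_m$, the terms of degree at least $N$ in $B_{j,m}(\delta_\gamma)$ have $w\geq(Nc-C_j)Q^m$. With \eqref{eq:approx}, this proves
\[
(\gamma T)^{[j]}\sim\sum_iM_{ij}X^i .
\]
Put $M(X,Y)\coloneqq\sum_{i,j}M_{ij}X^iY^j-T$. For $g,\gamma\in\Gamma_m$, the $j$-th term of $g\gamma(T)=\sum_j(\gamma T)^{[j]}\delta_g^j$ has $w\geq jcQ^m$. So $\delta_{g\gamma}\sim M$. By Lemma \ref{lem:unique}, the unit and associativity laws of $\Gamma$ give those of $M$. The commutator estimate gives $\delta_{g\gamma}-\delta_{\gamma g}\sim0$, so $M$ is commutative. Since $M(X,0)=X$, we have also proved (1).

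For (2), put $\gamma^\psi=\psi\gamma\psi^{-1}$ if $\psi\in G_K$, and $\gamma^\varphi=\gamma$. Then $\psi(\delta_\gamma)=h_\psi(\delta_{\gamma^\psi})$. Moreover, $\psi$ lowers $w$ by a bounded amount on the elements with $w\geq0$. Applying $\psi$ to the expansion of $\delta_{g\gamma}$ shows that $h_\psi(\delta_{g\gamma})\sim M^\psi(h_\psi(X),h_\psi(Y))$. The same function has expansion $h_\psi(M(X,Y))$, and we conclude by Lemma \ref{lem:unique}.

By uniqueness, $M$ is compatible with base change in $R$. So $\overline M$ is the law attached to the action on $E$. If $[p]_{\overline M}$ were zero, then $\overline\delta_{\gamma^p}\sim0$, contradicting \eqref{eq:sen}. Thus $\overline M$ has a finite height $h$, and for fixed $n$ we have $v(\overline\delta_{\gamma^{p^n}})=p^{hn}v(\overline\delta_\gamma)+O(1)$ as $\gamma\to1$. By \eqref{eq:sen}, the ratio $p^{hn}/Q^n$ lies between $c_1/c_2$ and $c_2/c_1$ for all $n$. Hence $h=d$.
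\end{proof}

\subsection{The equivariant deformation}

By Lazard's theorem \cite[\S19.4]{Haz78}, there is an isomorphism $\iota\colon\overline M\to\calG_0$ over $E^s$. We fix one, and for $\sigma\in G_K$ we put
\[
r_\sigma\coloneqq\iota^\sigma\circ\overline h_\sigma\circ\iota^{-1}.
\]
This is an automorphism of $\calG_0$, so it has coefficients in $\bfF_Q$ and belongs to $\calO_D^\times$. Each coefficient is continuous in $\sigma$, and hence locally constant. The cocycle relation follows from \eqref{eq:chain}. Another choice of $\iota$ conjugates $\rho$.

\begin{remark}\label{rem:basechange}
Let $K'/K$ be finite, with $LK'/K'$ totally ramified. The law attached to $LK'/K'$ is obtained from $\overline M$ by the change of variable in the proof of Lemma \ref{lem:taylor}. So its cocycle can be taken to be the restriction of $r$ to $G_{K'}$.
\end{remark}

We use two classical facts about a lift $\calG$ of $\calG_0$ to an artinian local ring $B$ whose residue field contains $\bfF_Q$. The residue field need not be perfect.
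\begin{itemize}
\item \emph{Moduli} \cite[Theorem 3.1]{LT66}. There is a law $\calG_u$ over $\Zp\bbrac{u_1,\dots,u_{d-1}}$, independent of $\calG$ and $B$, with the following property. For exactly one $u\in\frakm_B^{\oplus(d-1)}$, there is an isomorphism $\calG\to\calG_u$ reducing to the identity.
\item \emph{Rigidity} \cite[\S1.1]{Kat81}. A homomorphism between lifts is determined by its reduction. If $J$ is an ideal of a $B$-algebra with $p\in J$ and $J^n=0$, then $[p^n]$ kills $\calG(J)$. If $\frakm_B^n=0$ and $\widetilde a\in ZB\bbrac{Z}$ lifts $a\in\calO_D$, then $[p^n]\circ\widetilde a$ is an endomorphism of $\calG$ lifting $p^na$.
\end{itemize}
Taking $B=A^s$, we obtain a unique $u$ and a unique isomorphism $\widetilde\iota\colon M\to\calG_u$ lifting $\iota$.

\begin{proposition}\label{prop:deformation}
The coordinates of $u$ lie in $R^{\nr}$, and $\calG_u\in\Def(R)$. If the lift has a Frobenius structure, then $\calG_u\in\Def^\varphi(R)$, with $\Phi=\widetilde\iota^{\,\varphi}\circ h_\varphi\circ\widetilde\iota^{\,-1}$.
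\end{proposition}

\begin{proof}
An element of $E^s$ with open stabilizer in $G_K$ lies in $\overline k$. Otherwise, an infinite group acting faithfully on a local field would fix a closed subfield of finite index. By induction along the $\frakm$-adic filtration, an element of $A^s$ with open stabilizer lies in $R^{\nr}$.

The series $\widetilde r_\sigma\coloneqq\widetilde\iota^{\,\sigma}\circ h_\sigma\circ\widetilde\iota^{\,-1}$ is an isomorphism $\calG_u\to\calG_{\sigma(u)}$ lifting $r_\sigma$. On an open subgroup of $G_K$ we have $r_\sigma\in1+p^\ell\calO_D$. For such $\sigma$, rigidity shows that $r_\sigma$ also lifts to an automorphism of $\calG_u$, and so $\sigma(u)=u$. Thus $u$ has coordinates in $R^{\nr}$.

If there is a Frobenius structure, then $\Phi$ is a homomorphism $\calG_u\to\calG_u^{\Fr}$. It reduces to $Z^q$, because $h_\varphi$ does. By rigidity, the coefficients of $\widetilde r_\sigma$ and $\Phi$ are fixed by every element of $G_K$ that fixes $u$ and $\bfF_Q$. So they lie in $R^{\nr}$.
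\end{proof}

Conjugate lifts have the same $u$, since conjugation transforms $M$ by a change of variable that reduces to the identity. We have defined a map $\Lift(R)\to\Def(R)$, natural in the artinian ring $R$.

\section{From formal groups to lifts}\label{sec:canonical}

In this section, we construct a lift from an equivariant deformation. We then show that every lift with a Frobenius structure arises in this way.

\subsection{Kummer coordinates}

We begin in characteristic $p$. Define a ring homomorphism
\[
\alpha\colon E^s\longrightarrow E^s\bbrac{Z},\qquad\alpha(f)\coloneqq f(T+\iota^{-1}(Z)).
\]
By \eqref{eq:chain}, it satisfies
\begin{equation}\label{eq:alpha}
\alpha(\sigma f)=\alpha(f)^\sigma\circ r_\sigma\qquad(\sigma\in G_K).
\end{equation}
We write $\alpha_X$ and $\tau_X$ when the variable is called $X$. These maps act on series coefficientwise.

\begin{lemma}\label{lem:coaction}
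The map $\alpha$ is a coaction of $\calG_0$, that is, $\alpha_X\circ\alpha_Y=\alpha_{X\oplus Y}$.
\end{lemma}

\begin{proof}
Fix $N$. Since $r$ is continuous, we have $\iota^\gamma\circ\overline h_\gamma\equiv\iota\bmod Z^N$ for $\gamma$ near $1$. We expand this congruence in $\gamma$, using Lemma \ref{lem:taylor} and Proposition \ref{prop:law}(1). As $N$ is arbitrary, we get
\[
\iota^{\tau_X}\bigl(\overline M(X,Z)-X\bigr)=\iota(Z).
\]
Consequently,
\[
\tau_X(\alpha_Yf)=f\bigl(T+X+(\iota^{-1})^{\tau_X}(Y)\bigr)=f\bigl(T+\overline M(X,\iota^{-1}(Y))\bigr).
\]
It remains to replace $X$ by $\iota^{-1}(X)$.
\end{proof}

\begin{definition}
A \textbf{Kummer coordinate} of order $n\geq1$ is an element $x\in E^s$ with $v(x)>0$ and $\alpha(x)\equiv x\oplus Z\bmod Z^{Q^n}$. We denote the set of these by $\calX_n$.
\end{definition}

We have $\calX_{n+1}\subset\calX_n$. A Kummer coordinate has nonzero derivative, so it is not a $p$-th power. The cocycle relation shows that $\sigma*x\coloneqq r_\sigma^{-1}(\sigma x)$ defines an action of $G_K$ on $\calG_0(\frakm_{\bfC^\flat})$.

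\begin{proposition}\label{prop:kummer}
The set $\calX_n$ is nonempty. It is a coset of $[p^n]\calG_0(\frakm_{E^s})$, and it is stable under the action $*$.
\end{proposition}

\begin{proof}
Put $N=Q^n$, so that $\calG_0[p^n]=\operatorname{Spec}\bfF_p[Z]/Z^N$. Choose a finite separable extension $E'/E$ containing the coefficients of $\iota_{<N}$, and let $E''$ be its subfield of $N$-th powers. As $T$ is a $p$-basis of $E'$, the map $\alpha$ induces an isomorphism $E'\otimes_{E''}E'\cong E'[Z]/Z^N$. By Lemma \ref{lem:coaction}, $\operatorname{Spec}E'$ is therefore a $\calG_0[p^n]$-torsor over $E''$.

The group $\calG_0[p^n]$ also acts by translation on the closed disc of radius $|T|^N$ over $E''$. Twist this disc by the torsor. The result is an affinoid over $E''$ that becomes a disc over $E'$, so it is smooth and nonempty. It therefore has a point over a finite separable extension $E_1$ of $E''$. Such a point is an equivariant map from $\operatorname{Spec}E'E_1$ to the disc, that is, an element of $\calX_n$.

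An element $f\in E^s$ satisfies $\alpha(f)\equiv f\bmod Z^N$ exactly when it is an $N$-th power. Since $[p^n](y)=y^N$, the set $\calX_n$ is a coset as stated. Its stability follows from \eqref{eq:alpha}.
\end{proof}

\subsection{The canonical lift}

Let $\calG=\calG_u\in\Def(R)$. Choose a finite unramified extension $R'$ of $R$ that contains the coordinates of $u$ and whose residue field contains $\bfF_Q$. By rigidity, the $\widetilde r_\sigma$ have coefficients in $R'$, and so does $\Phi$ when it exists. We now regard $A^s$ simply as an $R$-algebra, with no action of $G_K$.

Let $n\geq\ell$. For $y\in\frakm_{E^s}$ with lift $\widetilde y\in\frakn$, the element $[p^n](\widetilde y)$ depends only on $y$. A \textbf{marking} of order $n$ is a map $s\colon\calX_n\to\frakn$ such that $s(x)$ lifts $x$ and
\begin{equation}\label{eq:marking}
s(x\oplus[p^n]y)=s(x)\oplus[p^n](\widetilde y)\qquad(x\in\calX_n,\ y\in\frakm_{E^s}).
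\end{equation}
Fix $x_0\in\calX_n$. Every lift of $x_0$ is the value $s(x_0)$ of exactly one marking. By Lemma \ref{lem:pbasis}, two markings differ by a unique automorphism of $A^s$ lifting the identity. A marking of order $n$ restricts to a marking of each higher order.

\begin{proposition}\label{prop:canonical}
Let $s$ be a marking of order $n$. There is a unique action of $G_K$ on the $R$-algebra $A^s$ that lifts the action on $E^s$ and satisfies
\begin{equation}\label{eq:action}
\sigma(s(x))=\widetilde r_\sigma(s(\sigma*x))\qquad(x\in\calX_n).
\end{equation}
Its ring of $H$-invariants is an $R$-lift $A_\calG$. If $\calG\in\Def^\varphi(R)$, then $A_\calG$ has a Frobenius structure characterized by
\begin{equation}\label{eq:frob}
\varphi(s(x))=\Phi(s(x))\qquad(x\in\calX_n).
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:pbasis}, each $\sigma$ has a unique lift satisfying \eqref{eq:action} for $x=x_0$. When $x_0$ is replaced by $x_0\oplus[p^n]y$, each side of \eqref{eq:action} is translated in $\calG^\sigma$ by $[p^n]$ of a lift of $\sigma(y)$. So \eqref{eq:action} holds for all $x$. By rigidity, $\widetilde r_{\sigma\sigma'}=\widetilde r_{\sigma'}^{\,\sigma}\circ\widetilde r_\sigma$. Hence
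\[
\sigma(\sigma'(s(x)))=\widetilde r_{\sigma'}^{\,\sigma}\bigl(\widetilde r_\sigma(s(\sigma*(\sigma'*x)))\bigr)=(\sigma\sigma')(s(x)),
\]
and the lifts form an action. In the same way, \eqref{eq:frob} for $x_0$ defines $\varphi$ and implies \eqref{eq:frob} for all $x$. The relation $\Phi^\sigma\circ\widetilde r_\sigma=\widetilde r_\sigma^{\,\Fr}\circ\Phi$ holds by rigidity, and it gives $\sigma\varphi=\varphi\sigma$.

Suppose that $\sigma$ fixes $R'$ and that $r_\sigma^{-1}=1+p^na$ with $a\in\calO_D$. Then $\widetilde r_\sigma^{\,-1}(Z)=Z\oplus[p^n](\widetilde a(Z))$. Proposition \ref{prop:kummer}, \eqref{eq:marking} and \eqref{eq:action} now give
\begin{equation}\label{eq:small}
\sigma(\calX_n)=\calX_n\qquad\text{and}\qquad\sigma(s(x))=s(\sigma x)\quad(x\in\calX_n).
\end{equation}
In particular, $s(x_0)$ has open stabilizer in $H$. This is also true for the tautological action of $H$ on $A^s$ over $A$. By Lemma \ref{lem:pbasis}, the two actions agree on an open normal subgroup $H'\subset H$.

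The ring $A'=(A^s)^{H'}$ is thus finite \'etale over $A$. The new action of $H/H'$ on this local ring is faithful on the residue field. So $A'$ is a finite \'etale Galois extension of $A_\calG\coloneqq(A^s)^H$. It follows that $A_\calG$ is flat over $R$ with reduction $E$. Choose $T_1\in A_\calG$ lifting $T$. By continuity, substituting $T_1$ for $T$ maps $R\pparen{T}$ into $A_\calG$. This is an isomorphism, because it is one modulo $\frakm$. In the coordinate $T_1$, the group $\Gamma$ and the map $\varphi$ act by substitutions.
\end{proof}

Up to a canonical isomorphism, $A_\calG$ does not depend on the marking or on its order. Its formation commutes with base change in $R$.

\begin{proposition}\label{prop:section}
The equivariant deformation attached to $A_\calG$ is $\calG$.
\end{proposition}

\begin{proof}
We rename the coordinate $T_1$ as $T$, and let $M$ be the law of $A_\calG$. Fix a marking $s$ of order $\ell$. For $x\in\calX_n$ with $n\geq\ell$, put
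\[
\iota_x\coloneqq\tau(s(x))\ominus s(x)\in ZA^s\bbrac{Z}.
\]
Its reduction is congruent to $\iota$ modulo $Z^{Q^n}$. If $n\geq\ell+N$, rigidity for the ideal $(\frakm,Z)$ of $A^s[Z]/Z^N$ gives
\begin{equation}\label{eq:const}
\tau(z)\equiv z\bmod Z^N\qquad\text{for all }z\in[p^n]\calG(\frakn).
\end{equation}
By \eqref{eq:marking}, $\iota_x\bmod Z^N$ is then independent of $x\in\calX_n$. These truncations define a series $\widetilde\iota$ lifting $\iota$. We must show that the series
\[
\Delta\coloneqq\widetilde\iota(M(X,Y))\ominus\widetilde\iota(X)\ominus\widetilde\iota(Y)
\]
is zero.

Fix $N$, take $n\geq\ell+N$ and $x\in\calX_n$, and put $y(\gamma)=\gamma(s(x))\ominus s(x)$ for $\gamma$ near $1$. Let $g,\gamma\in\Gamma_m$. By Lemma \ref{lem:taylor}, $y(\gamma)$ equals $\widetilde\iota_{<N}(\delta_\gamma)$ up to an error with $w\geq NcQ^m-O(1)$. By \eqref{eq:small} and \eqref{eq:marking}, $y(\gamma)$ lies in $[p^n]\calG(\frakn)$. So \eqref{eq:const} and Lemma \ref{lem:taylor} show that
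\[
y(g\gamma)\ominus y(g)\ominus y(\gamma)=g(y(\gamma))\ominus y(\gamma)
\]
also has $w\geq NcQ^m-O(1)$. Since $\delta_{g\gamma}\sim M$ and $N$ is arbitrary, these estimates say that $0\sim\Delta$. By Lemma \ref{lem:unique}, $\Delta=0$.
\end{proof}

\subsection{Lifts with a Frobenius structure}

\begin{proposition}\label{prop:frob}
An $R$-lift with a Frobenius structure is uniquely isomorphic to $(A_\calG,\varphi)$, where $\calG\in\Def^\varphi(R)$ is its equivariant deformation.
\end{proposition}

\begin{proof}
It suffices, for the existence, to find a marking that satisfies \eqref{eq:action} and \eqref{eq:frob} for the given actions of $G_K$ and $\varphi$. Put
\[
\Phi_\ell\coloneqq\Phi^{\Fr^{\ell-1}}\circ\dots\circ\Phi^{\Fr}\circ\Phi,\qquad\text{so that}\quad\widetilde\iota^{\,\varphi^\ell}\circ h_{\varphi^\ell}=\Phi_\ell\circ\widetilde\iota .
\]
Since $\Phi\equiv Z^q\bmod\frakm$, it maps $\frakm^iB$ into $\frakm^{i+1}B$ for every $R'$-algebra $B$ and $i\geq1$. Hence the value of the homomorphism $\Phi_\ell$ at a point depends only on the reduction of that point.

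Through $\varphi^\ell$, the ring $A^s$ is free over itself of rank $q^\ell$. By \eqref{eq:chain}, the formula $a\otimes b\mapsto a\tau(b)$ defines a map
\[
A^s\otimes_{\varphi^\ell(A^s)}A^s\longrightarrow B\coloneqq A^s\bbrac{Z}/(h_{\varphi^\ell})=A^s\bbrac{Z}/(\Phi_\ell\circ\widetilde\iota).
\]
It is a surjection between free modules of rank $q^\ell$, and so an isomorphism. By faithfully flat descent, $\varphi^\ell(A^s)$ consists of the $f$ such that $\tau(f)=f$ in $B$.

Choose $n\geq\ell$ with $Q^n\geq q^\ell$, and let $\widetilde x$ be any lift of $x\in\calX_n$. In $B$ we have $\tau(\widetilde x)\equiv\widetilde x\oplus\widetilde\iota(Z)\bmod\frakm$, and therefore
\[
\tau(\Phi_\ell(\widetilde x))=\Phi_\ell(\widetilde x)\oplus\Phi_\ell(\widetilde\iota(Z))=\Phi_\ell(\widetilde x).
\]
So there is a unique $s(x)\in A^s$ with $\varphi^\ell(s(x))=\Phi_\ell(\widetilde x)$. In other words, $s(x)$ is the unique lift $z$ of $x$ that satisfies $\varphi^\ell(z)=\Phi_\ell(z)$.

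The solutions of this equation in $\frakn$ form a subgroup of $\calG(\frakn)$. It contains $[p^n]\calG(\frakn)$, by rigidity. This proves \eqref{eq:marking}. The two sides of \eqref{eq:action} are lifts of $\sigma(x)$ satisfying $\varphi^\ell(z)=\Phi_\ell^\sigma(z)$. They are equal, because the right-hand side of this equation depends only on $\overline z$ and $\varphi$ is injective. Likewise, the two sides of \eqref{eq:frob} are lifts of $x^q$ satisfying $\varphi^\ell(z)=\Phi_\ell^{\Fr}(z)$, so they are equal.

For the uniqueness, suppose that $T+\varepsilon$ commutes with $P$, where $\varepsilon\in\frakm^iA$ and $i\geq1$. Then $\varepsilon\circ P\equiv P'\varepsilon\equiv0\bmod\frakm^{i+1}$, so $\varepsilon\in\frakm^{i+1}A$. Hence $\varepsilon=0$.
\end{proof}

\section{Arithmetic input from the Sen operator}\label{sec:sen}

In this section, we prepare the proof of Theorem \ref{thm:B}. We take $R=k$ throughout.

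\subsection{The period map}

Let $U\coloneqq\calG_0(\frakm_{\bfC^\flat})$, written additively. Since $[p](x)=x^Q$, it is a $\Qp$-Banach space for the norm $\|x\|\coloneqq v(x)^{-1/d}$. For $x\in\calX_n$ and $\gamma$ near $1$, put $y_x(\gamma)\coloneqq\gamma(x)\ominus x\in U$.

\begin{proposition}\label{prop:period}
There is an injective $\Qp$-linear map $\kappa\colon\frakg\to U$, equivariant for the adjoint action and the action $*$, and a constant $C$ with the following property. For all $n$ and $x\in\calX_n$, and all $m$ that are large in terms of $x$ and $n$,
\begin{equation}\label{eq:period}
\|y_x(\gamma)-\kappa(\log\gamma)\|\leq Cp^{-m-n}\qquad(\gamma\in\Gamma_m).
\end{equation}
\end{proposition}

\begin{proof}
The function $y_x$ has expansion $\tau(x)\ominus x$, which is congruent to $\iota$ modulo $Z^{Q^n}$. So for $x,x'\in\calX_n$, the expansions of
\[
y_x(g\gamma)-y_x(g)-y_x(\gamma)\qquad\text{and}\qquad y_x(\gamma)-y_{x'}(\gamma)
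\]
have no terms of degree less than $Q^n$. For $g,\gamma\in\Gamma_m$ and large $m$, these elements have valuation at least $c_1Q^{m+n}/2$. Their norms are thus at most $C_0p^{-m-n}$, where $C_0=(2/c_1)^{1/d}$.

For $\xi\in\frakg_0\coloneqq\log\Gamma_0$, put $\kappa_{x,m}(\xi)\coloneqq p^{-m}y_x(\exp(p^m\xi))$. The first estimate gives $\|\kappa_{x,m+1}(\xi)-\kappa_{x,m}(\xi)\|\leq C_0p^{1-n}$ for large $m$. By the ultrametric inequality and the second estimate, all the $\kappa_{x,m}$ with $x\in\calX_n$ and $m$ large in terms of $x$ agree to within $C_0p^{1-n}$. As $n\to\infty$, they converge uniformly to a bounded map $\kappa\colon\frakg_0\to U$.

This map is additive, by the first estimate and the congruence
\[
\exp(p^m(\xi+\xi'))\equiv\exp(p^m\xi)\exp(p^m\xi')\bmod\Gamma_{2m}.
\]
So it extends $\Qp$-linearly to $\frakg$, and \eqref{eq:period} holds. For $\gamma$ of large level $m$ we have $v(y_x(\gamma))\leq2c_2Q^m$. Hence $\|\kappa(\xi)\|\geq(2c_2)^{-1/d}$ for $\xi\in\frakg_0\setminus p\frakg_0$, and $\kappa$ is injective. Equivariance follows from the identity $\sigma*y_x(\gamma)=y_{\sigma*x}(\sigma\gamma\sigma^{-1})$.
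\end{proof}

\subsection{Approximate derivatives and the Sen operator}

Let $\chi$ be the cyclotomic character. By Ado's theorem, we may embed an open subgroup of $\Gamma$ in some $\operatorname{GL}_a(\Qp)$. Write $\overline\sigma$ for the image in $\Gamma$ of $\sigma\in G_K$. Sen's theory \cite{Sen80} gives a matrix $Y\in\operatorname{GL}_a(\bfC)$ such that
\begin{equation}\label{eq:senmatrix}
\sigma(Y)=\overline\sigma^{\,-1}\exp(\log\chi(\sigma)\,\Theta)\,Y
\end{equation}
on an open subgroup of $G_K$. The operator $\Theta$ lies in $\frakg\otimes\bfC$, does not depend on the embedding, and is fixed by $G_K$. It is nonzero, because the inertia group of $L/K$ is infinite. The Sen operator of the adjoint representation is $\ad\Theta$.

\begin{lemma}\label{lem:theta}
Let $\lambda\colon\frakg\otimes\bfC\to\bfC$ be a linear form. Suppose that for every $\varepsilon>0$ there are $z\in\bfC$ and a finite extension $K'/K$ such that
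\[
|\sigma(z)-z-\lambda(\log\overline\sigma)|\leq\varepsilon p^{-m}
\]
for all large $m$ and all $\sigma\in G_{K'}$ with $\overline\sigma\in\Gamma_m$. Then $\lambda(\Theta)=0$.
\end{lemma}

\begin{proof}
Extend $\lambda$ to all $a\times a$ matrices. Fix $\varepsilon$, with its $z$ and $K'$. Enlarge $K'$ so that it is Galois over $K$ and \eqref{eq:senmatrix} holds on $G_{K'}$. We may also assume that $K'$ contains an element $b$ with $|b-\lambda(\Theta)|\leq\varepsilon$, and the coefficients of a linear form $\lambda'$ as close as we wish to $W\mapsto\lambda(WY^{-1})$. Put $N_m\coloneqq K'L^{\Gamma_m}(\mu_{p^m})$. On $G_{N_m}$, formula \eqref{eq:senmatrix} gives
\[
\sigma(Y)-Y=(\log\chi(\sigma)\,\Theta-\log\overline\sigma)Y+O(p^{2m}).
\]
So for large $m$, the element $z'\coloneqq z+\lambda'(Y)$ satisfies
\begin{equation}\label{eq:cob}
|\sigma(z')-z'-b\log\chi(\sigma)|\leq\varepsilon p^{-m}\qquad(\sigma\in G_{N_m}).
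\end{equation}

Below, $C_1,C_2,\dots$ denote constants that depend only on $L/K$. By Sen's theorem \cite{Sen72}, the upper ramification breaks of $N_m/K$ are at most $e(m+C_1)$ once $m$ is large in terms of $K'$. Hence the differents satisfy
\[
v_p(\mathfrak d_{N_m/K})\leq m+C_2,\qquad v_p(\mathfrak d_{K(\mu_{p^j})/K})\geq j-C_2,
\]
and so $v_p(\mathfrak d_{N_m(\mu_{p^j})/N_m})\geq j-m-2C_2$ for $j\geq m$. This has two consequences. First, $N_m$ does not contain $\mu_{p^j}$ for $j>m+2C_2$, so some $\sigma_0\in G_{N_m}$ has $|\log\chi(\sigma_0)|\geq p^{-m-2C_2}$. Second, the degree of $N_m(\mu_{p^j})/N_m$ divides $p^{j-m}$, so the normalized trace of this extension has operator norm at most $C_3$.

By \eqref{eq:cob}, the absolute Galois group of $N_m(\mu_{p^\infty})$ moves $z'$ by at most $\varepsilon p^{-m}$. By Ax's theorem \cite{Ax70}, there are $j\geq m$ and $z''\in N_m(\mu_{p^j})$ with $|z'-z''|\leq C_4\varepsilon p^{-m}$. Apply the normalized trace to $\sigma_0(z'')-z''-b\log\chi(\sigma_0)$. It kills $\sigma_0(z'')-z''$, and we obtain $|b|\leq C_5\varepsilon$. Since $\varepsilon$ is arbitrary, $\lambda(\Theta)=0$.
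\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Suppose first that $R$ is artinian. The map is given by Proposition \ref{prop:deformation}. By Propositions \ref{prop:canonical} and \ref{prop:section}, $\calG\mapsto A_\calG$ is a natural section, and $\Lift^\varphi(R)\to\Def^\varphi(R)$ is surjective. It is injective by Proposition \ref{prop:frob}.

For general $R$, the uniqueness of $u$ and of lifts of homomorphisms gives $\Def(R)=\varprojlim\Def(R/\frakm^i)$, and similarly for $\Def^\varphi$. This defines the map. Given $\calG\in\Def(R)$, the canonical lifts over the rings $R/\frakm^i$ form an inverse system with surjective transition maps. A compatible choice of coordinates identifies its limit with $A_R$, which gives the section. The isomorphisms of Proposition \ref{prop:frob} are unique, so they also pass to the limit.
\end{proof}

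\begin{proof}[Proof of Theorem \ref{thm:B}]
We use the following facts from \cite[\S4.4 and \S8.2]{FF18}. The bundle $\calO_X(1/d)$ is stable of rank $d$ and degree $1$. Its space of sections is $B^{\varphi^d=p}$, which is isomorphic to $U$ as a Banach space with actions of $D$ and $G_K$. Evaluation at $\infty$ is given by the continuous $G_K$-equivariant maps $\theta\varphi^i\colon U\to\bfC$ for $0\leq i<d$. Semistable bundles of slope $0$ are trivial, and $H^0(X,\calO_X)=\Qp$.

The map $\kappa$ induces an equivariant map $\frakg\otimes\calO_X\to\calE_\rho$. Its image is generated by global sections, so all its slopes are nonnegative. If the image had rank less than $d$, stability would force its degree to be at most $0$. It would then be trivial, with a space of sections of dimension less than $d$. This contradicts the injectivity of $\kappa$. So the map is injective, and its cokernel has length $1$.

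By \eqref{eq:period}, Lemma \ref{lem:theta} applies to $\lambda=\theta\varphi^i\circ\kappa$, with $z=\theta\varphi^i(x)$ for $x\in\calX_n$ and $n$ large. So the map on fibers at $\infty$ kills $\Theta$. As $\Theta\neq0$, the cokernel is supported at $\infty$ and the kernel on the fiber is $\bfC\Theta$. This is the stated description of $\calE_\rho$. The cokernel is $\bfC\Theta\otimes\calO_X(\infty)|_\infty\cong\bfC(-1)$, because $\Theta$ is fixed by $G_K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We start with the last assertion. Let $\calG\in\Def^\varphi(\calO_F)$. For $\sigma\in W_K$ of degree $0$ or $1$, the element $\rho(\sigma)$ lifts to an endomorphism of $\calG$, namely $\widetilde r_\sigma^{\,-1}$ or $\widetilde r_\sigma^{\,-1}\circ\Phi$. In characteristic $0$, an endomorphism is determined by its linear term. So $\rho(W_K)$ is abelian.

Conversely, suppose that $\rho(W_K)$ lies in a maximal subfield $F'$ of $D$. An element of $\calO_{F'}$ commutes with a series whose leading term has degree $q$, so its linear coefficient lies in $k$. This embeds the residue field of $F'$ in $k$. Let $F$ be the corresponding unramified extension of $F'$, with residue field $k$. Over $\overline k$, the law $\calG_0$ is a formal $\calO_{F'}$-module of height $1$. It has a unique lift $\calG$ over $\calO_F^{\nr}$, and $\calO_{F'}$-linear homomorphisms between such modules lift uniquely \cite{LT65}, \cite[\S4]{Dri74}. The maps $r_\sigma\colon\calG_0\to\calG_0^\sigma$ and $\Pi\colon\calG_0\to\calG_0^{\Fr}$ are $\calO_{F'}$-linear. For $r_\sigma$, this is the statement that $F'$ commutes with $\rho(W_K)$, extended to $G_K$ by continuity. Hence $\calG\in\Def^\varphi(\calO_F)$, and Theorem \ref{thm:A} applies.

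The implication (1)$\Rightarrow$(2) is clear. For (2)$\Rightarrow$(3), let $\Lambda\coloneqq\Zp[\rho(I_K)]\subset\calO_D$, and suppose that $a,b\in\Lambda$ do not commute. As $\Lambda[1/p]$ is a division algebra, we have $p^n\in\Lambda(ab-ba)$ for some $n$. If $\Lift(R)$ is nonempty, Theorem \ref{thm:A} gives $\calG\in\Def(R)$. The ring $\Lambda$ acts on $\calG$, and the linear terms define a ring homomorphism $\Lambda\to R^{\nr}$. It kills $ab-ba$, so $p^nR=0$. Thus (2) fails.

Assume (3), and let $\calO_0$ be the ring of integers of the field $\Qp[\rho(I_K)]$. It is normalized by $\rho(W_K)$. Fix $\sigma\in W_K$ of degree $1$. Some power $\rho(\sigma)^a$ with $a\geq1$ centralizes $\calO_0$. Then $\rho(W_{K'})$ is abelian for the unramified extension $K'/K$ of degree $a$. By Remark \ref{rem:basechange} and the last assertion, (4) holds. The same two statements give (4)$\Rightarrow$(3).

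It remains to prove (3)$\Rightarrow$(1). Consider the closed subspace of the Lubin--Tate space over $W(\overline k)$ on which the action of $\calO_0$ lifts. By \cite[\S4]{Dri74}, its ring $\mathcal R$ is a power series ring over $\breve\calO_0$, the completed maximal unramified extension of $\calO_0$. This subspace is stable under $G_K$, and $I_K$ acts trivially on it. The element $\sigma$ preserves $\breve\calO_0$, and $\sigma^a$ fixes $\calO_0$. By Galois descent, $\breve\calO_0=\calO_F^{\nr}$, where $\calO_F$ is the ring of $\sigma$-invariants and has residue field $k$.

We construct a $\sigma$-equivariant local $\breve\calO_0$-algebra map $\mathcal R\to\breve\calO_0$ modulo successive powers of $\varpi_F$. At each step, the possible extensions form an affine space over $\overline k$, on which $\sigma$ acts by a bijection with $\Fr$-semilinear linear part. By Lang's theorem, this bijection has a fixed point. In the limit we obtain an element of $\Def(\calO_F)$, and Theorem \ref{thm:A} gives (1).
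\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
If $d=1$, then $\calG_0$ has only one deformation. It is defined over $\Zp$, and all of $\calO_D=\Zp$ lifts to it. So $\Def^\varphi(R)$ has one element, which proves (1).

The group $W_K$ acts on $D=\End(\calE_\rho)$ by conjugation through $\rho$. Suppose that the conditions of Theorem \ref{thm:C} hold. Then a subfield $F'\subset D$ of degree $d$ acts on $\calE_\rho$ and commutes with $G_{K'}$, for all large $K'$. Since $\bfC(-1)$ has no $G_{K'}$-invariants, \eqref{eq:modif} gives
\[
H^0(X,\calE_\rho)^{G_{K'}}=\frakg^{G_{K'}}.
\]
For large $K'$, this is the center of $\frakg$. So the center is an $F'$-vector space, and it is either $0$ or $\frakg$.

If $\Gamma$ is abelian, it follows that $F'$ acts on $\frakg$ compatibly with \eqref{eq:modif}. It therefore preserves the line $\bfC\Theta$. Conversely, a subfield of $\End(\frakg)$ of degree $d$ that preserves this line acts equivariantly on $\calE_\rho$, by Theorem \ref{thm:B}. It is then a maximal subfield of $D$ centralizing $\rho(W_K)$, so $\rho(W_K)$ is abelian. This proves (2).

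For (3), suppose again that the conditions of Theorem \ref{thm:C} hold. If the center of $\frakg$ is nonzero, we have just seen that $\frakg$ is abelian. If $-1$ is not an eigenvalue of $\ad\Theta$, there is no nonzero $G_{K'}$-equivariant map $\frakg\otimes\bfC\to\bfC(-1)$. So $F'$ preserves the subsheaf $\frakg\otimes\calO_X$ in \eqref{eq:modif}. Then $\frakg$ is an $F'$-line on which every $\ad\xi$ is $F'$-linear. Since $\ad\xi$ kills $\xi$, the algebra $\frakg$ is again abelian. Hence, under the hypotheses of (3), condition (2) of Theorem \ref{thm:C} fails, as claimed.

For (4), choose $K'$ such that $r(G_{K'})\subset1+p^n\calO_D$, the extension $LK'/K'$ is totally ramified, and $k'$ has $Q^a$ elements for some $a$. Let $\calG$ be any lift of $\calG_0$ to $\mathbf{Z}/p^n$. By rigidity, $r_\sigma$ lifts to an automorphism of $\calG$ for every $\sigma\in G_{K'}$. The Frobenius $Z^{Q^a}$ lifts to $[p^a]$. We conclude by Remark \ref{rem:basechange} and Theorem \ref{thm:A}.
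\end{proof}

\begin{thebibliography}{DDMS99}

\bibitem[Ax70]{Ax70} J.~Ax, \emph{Zeros of polynomials over local fields---the Galois action}, J. Algebra \textbf{15} (1970), 417--428.

\bibitem[Ber14]{Ber14} L.~Berger, \emph{Lifting the field of norms}, J. \'Ec. polytech. Math. \textbf{1} (2014), 29--38.

\bibitem[BC16]{BC16} L.~Berger and P.~Colmez, \emph{Th\'eorie de Sen et vecteurs localement analytiques}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{49} (2016), 947--970.

\bibitem[DDMS99]{DDMS99} J.~D. Dixon, M.~P.~F. du Sautoy, A.~Mann and D.~Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.

\bibitem[Dri74]{Dri74} V.~G. Drinfeld, \emph{Elliptic modules}, Math. USSR-Sb. \textbf{23} (1974), 561--592.

\bibitem[FF18]{FF18} L.~Fargues and J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque \textbf{406} (2018).

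\bibitem[Fon90]{Fon90} J.-M. Fontaine, \emph{Repr\'esentations $p$-adiques des corps locaux. I}, in: The Grothendieck Festschrift II, Birkh\"auser, 1990, 249--309.

\bibitem[Haz78]{Haz78} M.~Hazewinkel, \emph{Formal groups and applications}, Academic Press, 1978.

\bibitem[Kat81]{Kat81} N.~Katz, \emph{Serre--Tate local moduli}, in: Surfaces alg\'ebriques, Lecture Notes in Math. \textbf{868}, Springer, 1981, 138--202.

\bibitem[Lub94]{Lub94} J.~Lubin, \emph{Nonarchimedean dynamical systems}, Compositio Math. \textbf{94} (1994), 321--346.

\bibitem[LS07]{LS07} J.~Lubin and G.~Sarkis, \emph{Extrinsic properties of automorphism groups of formal groups}, J. Algebra \textbf{315} (2007), 874--884.

\bibitem[LT65]{LT65} J.~Lubin and J.~Tate, \emph{Formal complex multiplication in local fields}, Ann. of Math. (2) \textbf{81} (1965), 380--387.

\bibitem[LT66]{LT66} J.~Lubin and J.~Tate, \emph{Formal moduli for one-parameter formal Lie groups}, Bull. Soc. Math. France \textbf{94} (1966), 49--59.

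\bibitem[Poy22]{Poy22} L.~Poyeton, \emph{Formal groups and lifts of the field of norms}, Algebra Number Theory \textbf{16} (2022), 261--290.

\bibitem[SW13]{SW13} P.~Scholze and J.~Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. \textbf{1} (2013), 145--237.

\bibitem[Sen72]{Sen72} S.~Sen, \emph{Ramification in $p$-adic Lie extensions}, Invent. Math. \textbf{17} (1972), 44--50.

\bibitem[Sen80]{Sen80} S.~Sen, \emph{Continuous cohomology and $p$-adic Galois representations}, Invent. Math. \textbf{62} (1980), 89--116.

\bibitem[Wei26]{Wei26} X.~Wei, \emph{On Berger's conjecture}, preprint (2026), arXiv:2612.51034.

\bibitem[Win83]{Win83} J.-P. Wintenberger, \emph{Le corps des normes de certaines extensions infinies de corps locaux; applications}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{16} (1983), 59--89.

\bibitem[Yua26]{Yua26} Y.~Yuan, \emph{Non-liftability of the field of norms of the $p$-adic false Tate curve extension}, preprint (2026), arXiv:2610.35006.

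\end{thebibliography}

\end{document}
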